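\documentclass[a4paper,11pt,twoside,reqno]{amsart}

\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Bem}[Thm]{Remark}

\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\s}{\mathbb{S}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\renewcommand{\epsilon}{\varepsilon}
\numberwithin{equation}{section}

\title{On Einstein metrics on products of spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study Einstein metrics on $\s^k\times Q$, where $Q$ is a closed Einstein manifold of positive scalar curvature and of dimension $2\le q\le 6$. B\"ohm found infinitely many such metrics when $k\ge3$ and $k+q\le 9$. We remove the bound on the dimension: for every $k\ge4$ there are infinitely many Einstein metrics on $\s^k\times Q$, all with generic holonomy. In particular, each of $\s^2\times\s^k$, $\s^3\times\s^k$ and $\s^4\times\s^k$ carries infinitely many Einstein metrics for all $k\geq 3$. We also show that the number of unstable directions of the new metrics tends to infinity.
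\end{abstract}

\maketitle

\section{Introduction}
Let $(M,g)$ be a closed Riemannian manifold of dimension $n$. This article is about Einstein metrics, i.e. solutions of
\begin{align}\label{einstein}
\Ric=\Lambda g.
\end{align}
They are the critical points of the total scalar curvature among metrics of fixed volume. We only consider $\Lambda>0$, and we scale so that $\Lambda=n-1$.

\smallskip

One of the basic questions about \eqref{einstein} is how many solutions a given manifold can carry, and spheres and their products are the standard test cases. In 1998 B\"ohm \cite{Bo} constructed infinitely many Einstein metrics on $\s^5,\dots,\s^9$ and on $\s^k\times\s^q$ for $k\ge3$, $q\ge2$ and $k+q\le9$. In his construction $\s^q$ may be replaced by any Einstein manifold $Q^q$ of positive scalar curvature. The metrics on $\s^k\times Q$ are doubly warped products which accumulate at the sine cone over $\s^{k-1}\times Q$. They exist because solutions oscillate around this cone, and the oscillation stops in dimension ten. This raises the question whether such infinite sequences exist on $\s^k\times Q$ in higher dimensions.

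\smallskip

Beyond dimension nine the doubly warped ansatz has so far produced only a few metrics. Nienhaus and Wink \cite{NW} found three on $\s^{10}$, and computer-assisted proofs by Buttsworth and Hodgkinson \cite{BH} and by Wang \cite{Wa} gave further examples on $\s^{11},\s^{12},\s^{13}$. On $\s^3\times\s^7$ a metric which is not a product was obtained by Wang \cite{Wa} and by Huang \cite{Hu}. The work closest to ours is that of Siffert \cite{Si26}, who found infinitely many metrics with three warping functions on certain products $\s^{2p+1}\times\s^q$, all of which lie in B\"ohm's range of dimensions.

Infinite families of other origins are known. Wang and Ziller \cite{WZ} constructed collapsing sequences of homogeneous Einstein metrics on $\s^2\times\s^{2l+1}$. Odd-dimensional spheres of dimension at least five carry infinitely many Sasaki--Einstein metrics \cite{BGK,LST}, and these, like B\"ohm's metrics on spheres, can be used as factors of Riemannian products. None of this applies to $\s^2\times\s^{2l}$, $\s^3\times\s^{2l}$ or $\s^4\times\s^{2l}$ with $l\ge5$. To our knowledge only finitely many Einstein metrics were known on each of these manifolds.

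\medskip

We work with the following ansatz. Fix integers
\[
p,q\ge2,\qquad m\ge1,\qquad d:=p+q\le8,\qquad \Lambda:=d+m=n-1 .
\]
Let $g_1$ be the round metric on $\s^p$ with $\Ric=(d-1)g_1$. Let $g_2$ be a metric on $Q^q$ with $\Ric=(d-1)g_2$, and let $g_3$ be a round metric on $\s^m$, with $\Ric=\kappa g_3$. On $(0,T)\times\s^p\times Q\times\s^m$ consider
\begin{align}\label{ansatz}
g=dt^2+f_1^2(t)g_1+f_2^2(t)g_2+f_3^2(t)g_3 .
\end{align}
Put $(d_1,d_2,d_3)=(p,q,m)$, $L_i=f_i'/f_i$, $L=\sum d_iL_i$ and
\[
r_1=\frac{d-1}{f_1^2},\qquad r_2=\frac{d-1}{f_2^2},\qquad r_3=\frac{\kappa}{f_3^2}.
\]
Then \eqref{einstein} is equivalent to the system
\begin{align}
\label{tangential} L_i'+LL_i&=r_i-\Lambda,\qquad i=1,2,3,\\
\label{radial} L'+\sum d_iL_i^2&=-\Lambda,
\end{align}
see \cite{EW}. If $\s^p$ collapses smoothly at $t=0$ and $\s^m$ collapses smoothly at $t=T$, we obtain an Einstein metric on $\s^{p+m+1}\times Q$. The system has the explicit solution
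\begin{align}\label{singular}
f_1=f_2=\sin t,\qquad f_3=\cos t,\qquad \kappa=m-1 .
\end{align}
Its metric $g_\infty$ is smooth at $t=\pi/2$. At $t=0$ it is singular along an $m$-sphere, with normal cone the cone over $\s^p\times Q$. The dimension of this cone does not depend on $m$, so solutions oscillate around $g_\infty$ however large $n$ is.

Our main result is the following.

\begin{Thm}\label{thm:main}
Let $Q$ be a closed connected Einstein manifold of positive scalar curvature with $2\le\dim Q\le6$, and let $k\ge4$. Then $\s^k\times Q$ carries a sequence $g^{(j)}$ of pairwise non-homothetic Einstein metrics with $\Lambda=n-1$ and restricted holonomy group $SO(n)$, where $n=k+\dim Q$. Their volumes are bounded away from zero, and the maxima of their sectional curvatures tend to infinity.
\end{Thm}

In particular, none of these metrics is locally a Riemannian product. Together with B\"ohm's theorem for $k=3$ this gives the next statement.

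\begin{Cor}\label{cor}
For all $k\ge3$ and $2\le q\le6$ the manifold $\s^k\times\s^q$ carries infinitely many pairwise non-homothetic Einstein metrics which are not Riemannian products.
\end{Cor}

The proof follows the scheme by which Branding and Siffert \cite{BS}, extending work of Bizo\'n and Chmaj \cite{BC}, obtained infinitely many $p$-harmonic self-maps of spheres. A Lyapunov function controls the solutions of a shooting problem, their rotation number around a singular solution is shown to be unbounded, and a connecting orbit is found between orbits which leave a suitable region on different sides. Here there are two shooting parameters and two closing conditions. The rotation number deals with one of them, and a sign-preserving system for the curvature deals with the other. The two are combined by an exit argument of Wa\.zewski type.

Several other ingredients have predecessors. The Lyapunov function is B\"ohm's, and Proposition \ref{prop:convergence} is a version of his convergence theorem \cite{Bo}. A rotation index for the Einstein equation is used in \cite{NW}. The idea of placing a low-dimensional oscillation along a singular orbit of a high-dimensional manifold appears for harmonic maps in \cite{Si16}. The shrinking solitons of Angenent and Knopf \cite{AK} correspond formally to $m=\infty$.

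\begin{Bem}
The bound $\dim Q\le6$ comes from $p\ge2$ and $p+q\le8$. Our method says nothing about products of two spheres which both have dimension at least seven. Nor does it decide whether $\s^{2l}$ itself carries infinitely many Einstein metrics for $l\ge5$.
\end{Bem}

Finally we consider stability. An Einstein metric is called unstable if the Lichnerowicz Laplacian $\Delta_L$ has an eigenvalue below $2\Lambda$ on trace-free and divergence-free symmetric $2$-tensors, or TT-tensors for short. For the instability of B\"ohm's metrics see \cite{GHP,Ve}.

\begin{Thm}\label{thm:stability}
Let $N\in\N$. For all sufficiently large $j$, the Lichnerowicz Laplacian of $g^{(j)}$ has at least $N$ eigenvalues below $-N$ on TT-tensors, counted with multiplicity.
\end{Thm}

\medskip

\textbf{Organisation:}
Section \ref{sec:existence} contains the shooting argument and the proof of Theorem \ref{thm:main}. In Section \ref{sec:stability} we compute the second variation at $g_\infty$ and deduce Theorem \ref{thm:stability}.

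\section{Proof of Theorem \ref{thm:main}}\label{sec:existence}

We treat $\kappa$ as a real parameter with $|\kappa-m+1|\le1$. For $m=1$ only $\kappa=0$ has a geometric meaning, and this value will be forced by Lemma \ref{lem:exit}. The letters $C,c$ denote positive constants which depend only on $p,q,m$.

Let $V=\prod f_i^{d_i}$, so that $L=V'/V$. Equation \eqref{tangential} can be written as
\begin{align}\label{flux}
(VL_i)'=V(r_i-\Lambda),
\end{align}
and it implies
\begin{align}\label{trace}
L'=-L^2+\sum d_ir_i-\Lambda^2 .
\end{align}
Hence, given \eqref{tangential}, equation \eqref{radial} is equivalent to
\begin{align}\label{constraint}
L^2-\sum d_iL_i^2=\sum d_ir_i-\Lambda(\Lambda-1).
\end{align}
By the Cauchy--Schwarz inequality, \eqref{radial} also gives
\begin{align}\label{riccati}
L'\le-L^2/\Lambda .
\end{align}

We begin with the singular initial value problem. Its solvability is well known \cite{Bo,EW}. We include a proof because we need uniqueness under weak assumptions.

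\begin{Lem}\label{lem:local}
Consider \eqref{tangential} for any number of factors, with $\sum d_i=\Lambda$ and $r_i=\rho_i/f_i^2$. Let $u_0>0$ satisfy $(d_1-1)u_0^2=\rho_1$, and let $a_i>0$ for $i\ge2$. For small $t>0$ there is exactly one solution with
\[
f_1(0)=0,\qquad f_1'=u_0+O(t^2),\qquad f_i=a_i+O(t^2),\qquad f_i'=O(t)\qquad(i\ge2).
\]
The functions $f_1'$, $f_i$ and $L_i/f_1$, $i\geq 2$, are analytic in $f_1^2$ and in the parameters $a_i,\rho_i$, $i\ge 2$. If $d_1\ge2$, the solution satisfies \eqref{radial}. If the first factor is a round sphere of radius $1/u_0$, the metric extends smoothly over $t=0$.
\end{Lem}

\begin{proof}
Put $\tau=f_1^2$, $u=f_1'$ and $\alpha_i=L_i/f_1$ for $i\ge2$, and let $\alpha=\sum_{i\ge2}d_i\alpha_i$. The system becomes
\begin{align*}
2\tau u\,\frac{du}{d\tau}&=\rho_1-(d_1-1)u^2-\tau(u\alpha+\Lambda),\\
2\tau u\,\frac{df_i}{d\tau}&=\tau\alpha_if_i,\\
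2\tau u\,\frac{d\alpha_i}{d\tau}&=\frac{\rho_i}{f_i^2}-\Lambda-(d_1+1)u\alpha_i-\tau\alpha\alpha_i .
\end{align*}
Write this as $\tau\,dx/d\tau=\Psi(\tau,x)$ with $x=(u,f_i,\alpha_i)$. Let $x_0$ be the zero of $\Psi(0,\cdot)$ with $u=u_0$ and $f_i=a_i$. By \eqref{flux}, the stated asymptotics are equivalent to $x=x_0+\tau\xi$ with $\xi$ bounded.

The matrix $\mathcal A=\partial_x\Psi(0,x_0)$ is triangular, with eigenvalues $1-d_1$, $0$ and $-(d_1+1)/2$. Thus $\|s^{-\mathcal A}\|$ is bounded by a multiple of $s^{-1/2}$ for $0<s\le1$. The equation for $\xi$ has the form
\[
\tau\frac{d\xi}{d\tau}+(I-\mathcal A)\xi=b+\tau G(\tau,\xi)
\]
with $b$ constant and $G$ analytic. Its bounded solutions are the solutions of
\[
\xi(\tau)=\int_0^1s^{-\mathcal A}\big(b+s\tau G(s\tau,\xi(s\tau))\big)\,ds .
\]
For small $\tau$ the right-hand side is a contraction on any sufficiently large ball in the supremum norm. This holds for continuous functions of $\tau>0$ as well as for holomorphic functions of $\tau$ and the parameters. Existence, uniqueness and analyticity follow.

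The difference $H$ of the two sides of \eqref{constraint} satisfies $H'=-2LH$. So $V^2H$ is constant. It is also $O(t^{2d_1-2})$, hence it vanishes if $d_1\ge2$.

For the last claim use coordinates $y\in\R^{d_1+1}$ with $|y|=f_1/u_0$. The metric is then $|dy|^2+(u_0^2/u^2-1)\,d|y|^2+\sum_{i\ge2}f_i^2g_i$, which is smooth at $y=0$.
\end{proof}

For $\epsilon>0$ we call the maximal solution with
\[
f_1(0)=0,\qquad f_1'(0)=\sqrt{\tfrac{d-1}{p-1}},\qquad f_2(0)=\epsilon,\qquad f_3(0)=1
\]
the \emph{$(\epsilon,\kappa)$-orbit}. We can also apply Lemma \ref{lem:local} with $\s^p\times Q$ regarded as a single factor of dimension $d$. This gives a solution with $f_1=f_2$, $f_1(0)=0$, $f_1'(0)=1$ and $f_3(0)=1$, which we call the \emph{$(0,\kappa)$-orbit}. The $(0,m-1)$-orbit is \eqref{singular}. All orbits satisfy \eqref{radial}.

It is convenient to pass to the variables
\[
\varphi=f_1^{p/d}f_2^{q/d},\qquad \ell=\frac{\varphi'}{\varphi},\qquad w=\log\frac{f_1}{f_2}.
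\]
Then $L=d\ell+mL_3$ and $r_2=e^{2w}r_1$. Subtracting the first two equations in \eqref{tangential} gives
\begin{align}\label{w}
w''+Lw'+Uw=0,\qquad U:=r_1\frac{e^{2w}-1}{w},
\end{align}
where $U=2r_1$ if $w=0$. Note that $0<U\le2\max(r_1,r_2)$.

\begin{Lem}\label{lem:lyapunov}
Let $\beta=\frac{pq}{d^2(d-1)}$ and
\[
W:=P(w)+\beta\varphi^2w'^2,\qquad P(w):=\tfrac pd\,e^{-2qw/d}+\tfrac qd\,e^{2pw/d}.
\]
Then $W\ge1$, with equality only where $w=w'=0$. Along every orbit we have
\begin{align}
\label{W'} W'&=-2\beta\varphi^2w'^2(L-\ell),\\
\label{W-constraint} d(d-1)\Big(\ell^2-\frac{W}{\varphi^2}\Big)&=mr_3-\Lambda(\Lambda-1)-2dm\ell L_3-m(m-1)L_3^2 .
\end{align}
\end{Lem}

\begin{proof}
The function $P$ is strictly convex and proper, with minimum $P(0)=1$. We have $2\beta\varphi^2(r_1-r_2)=-P'(w)$ and $w''=-Lw'+r_1-r_2$, which gives \eqref{W'}. Moreover,
\[
pr_1+qr_2=d(d-1)\frac{P(w)}{\varphi^2},\qquad pL_1^2+qL_2^2=d\ell^2+d(d-1)\beta w'^2 .
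\]
Inserting these identities into \eqref{constraint} gives \eqref{W-constraint}.
\end{proof}

The next lemma controls the orbits on an interval which does not depend on $\epsilon$.

\begin{Lem}\label{lem:uniform}
There is $t_0>0$ such that every $(\epsilon,\kappa)$-orbit with $0<\epsilon<t_0$ exists on $(0,t_0]$ and satisfies there
\begin{align}\label{uniform}
|L_3|\le Ct,\qquad c\le t\ell\le C,\qquad t(L-\ell)\ge c,\qquad \Big|\frac{\varphi'^2}{W}-1\Big|\le Ct^2\le\frac12 .
\end{align}
On $[\epsilon,t_0]$ we have in addition $W\le C$ and $t/2\le\varphi\le Ct$.
\end{Lem}

\begin{proof}
Consider the largest initial subinterval of $(0,t_0]$ on which the orbit exists, $L>0$ and $|\log f_3|<1$. There $V$ increases, so \eqref{flux} gives $|L_3|\le Ct$ and $|\log f_3|\le Ct^2$. By \eqref{trace} we have $L'\ge-L^2-C$. Since $L(0+)=\infty$, this and \eqref{riccati} yield
\[
\frac1{2t}\le L\le\frac\Lambda t
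\]
if $t_0$ is small. By \eqref{constraint} we also have $\sum d_iL_i^2\le L^2+C$. Hence the subinterval is all of $(0,t_0]$. After decreasing $t_0$, the bounds \eqref{uniform} follow from $d\ell=L-mL_3$ and \eqref{W-constraint}. In particular $W$ is nonincreasing, $\varphi'\ge1/2$ and $\varphi\ge t/2$.

It remains to bound $W(\epsilon)$. Equation \eqref{flux} gives $L_2\ge-\Lambda t$. So $f_2\ge\epsilon/2$ if $t_0$ is small, and a second application of \eqref{flux} gives $L_2\le Ct/\epsilon^2$. Thus $qL_2+mL_3\le K:=C/\epsilon$ on $(0,\epsilon]$. Wherever $L>K$ on this interval, \eqref{radial} implies
\[
L'\le-pL_1^2\le-(L-K)^2/p .
\]
Therefore $L\le K+p/t$ on $(0,\epsilon]$. As $V/t^p\to f_1'(0)^p\epsilon^q$ for $t\to0$, integration gives $V(\epsilon)\le C\epsilon^d$, that is, $\varphi(\epsilon)\le C\epsilon$. Hence $W(\epsilon)\le2\varphi(\epsilon)^2\ell(\epsilon)^2\le C$. By monotonicity $W\le C$ on $[\epsilon,t_0]$. There we also get $\varphi'\le C$ and thus $\varphi\le Ct$.
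\end{proof}

\begin{Prop}\label{prop:convergence}
Let $\epsilon_j\to0$ and $\kappa_j\to\kappa$. Then the $(\epsilon_j,\kappa_j)$-orbits converge to the $(0,\kappa)$-orbit, smoothly on compact subsets of the interval of existence of the latter.
\end{Prop}

\begin{proof}
By Lemma \ref{lem:local} we may assume $\epsilon_j>0$. By Lemma \ref{lem:uniform}, every subsequence has a further subsequence which converges smoothly on compact subsets of $(0,t_0]$. The limit is a solution which satisfies all bounds of that lemma on the whole of $(0,t_0]$. We identify this limit.

Let a dot denote the derivative with respect to $\sigma=\log t$. The functions $w$, $\dot w$, $tL_i$ and $t^2r_i$ are bounded. By \eqref{tangential} so are their $\sigma$-derivatives. From
\begin{align}\label{ddot}
\ddot w=(1-tL)\dot w+t^2(r_1-r_2)
\end{align}
we see that the second and third $\sigma$-derivatives of $w$ are bounded. By \eqref{W'} we have $\dot W\le-c\,\dot w^2$. Since $W$ is bounded, $\dot w$ is square integrable near $\sigma=-\infty$. It follows that $\dot w\to0$ and then $\ddot w\to0$ as $\sigma\to-\infty$. Now \eqref{ddot} and $\varphi\le Ct$ show that $w\to0$, so that $W(0+)=1$. But $W$ is nonincreasing and $W\ge1$. Therefore $W\equiv1$ and $w\equiv0$.

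The limit thus satisfies $f_1=f_2=\varphi$, $\varphi(0)=0$, $\varphi'=1+O(t^2)$, $f_3=1+O(t^2)$ and $f_3'=O(t)$. By Lemma \ref{lem:local} it is the $(0,\kappa)$-orbit. Beyond $t_0$ the claim follows from continuous dependence on initial data and parameters.
\end{proof}

Next we fix a time $t_1<\pi/2$, so close to $\pi/2$ that the solution \eqref{singular} satisfies
\begin{align}\label{entry}
|\log f_1|,\,|\log f_2|<\tfrac1{20},\qquad L_1^2+L_2^2<1,\qquad L<-20\Lambda\qquad\text{at }t=t_1 .
\end{align}
By Lemma \ref{lem:local} and Proposition \ref{prop:convergence} there are $\epsilon_0>0$ and $\delta_0\in(0,1)$ with the following properties. All orbits with
\begin{align}\label{range}
0\le\epsilon\le\epsilon_0,\qquad|\kappa-m+1|\le\delta_0
\end{align}
exist on $(0,t_1]$ and satisfy \eqref{entry}. Their data at $t_1$ depend continuously on $(\epsilon,\kappa)$. Those with $\epsilon=0$ satisfy $\ell>0>L_3$ on $(0,t_1]$. From now on we assume \eqref{range}.

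If $\epsilon>0$, then $w\to-\infty$ and $tw'\to1$ as $t\to0$. Since \eqref{w} is linear and homogeneous in $w$, the vector $(w,tw')$ never vanishes. We write it as a positive multiple of $(\sin\theta,\cos\theta)$, with $\theta$ continuous and $\theta(0+)=-\pi/2$. The \emph{rotation number} of the orbit is
\[
\Omega(\epsilon,\kappa):=\theta(t_1)/\pi .
\]
It is continuous for $\epsilon>0$, because $w<0<w'$ on an initial interval which can be chosen locally uniformly in the parameters.

\begin{Prop}\label{prop:omega}
We have $\Omega(\epsilon,\kappa)\to\infty$ as $\epsilon\to0$, uniformly in $\kappa$.
\end{Prop}

\begin{proof}
Equation \eqref{w} gives
\begin{align}\label{theta}
t\theta'=\cos^2\theta+(tL-1)\sin\theta\cos\theta+t^2U\sin^2\theta .
\end{align}
Along the $(0,\kappa)$-orbits we have $tL\to d$ and $t^2U\to2(d-1)$ as $t\to0$, uniformly in $\kappa$. The quadratic form $x^2+(d-1)xy+2(d-1)y^2$ is positive definite, since $d\le8$. By Proposition \ref{prop:convergence} there are therefore $c>0$ and $t_3\in(0,t_1)$ with the following property. For every $t_2\in(0,t_3)$ we have $t\theta'\ge c$ on $[t_2,t_3]$ for all $\kappa$, provided that $\epsilon>0$ is small enough.

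By \eqref{theta}, $\theta$ can cross a multiple of $\pi$ only upwards. Hence $\theta(t_2)>-\pi$ and $\theta(t_1)>\theta(t_3)-\pi$, and we obtain
\[
\pi\Omega(\epsilon,\kappa)\ge c\log(t_3/t_2)-2\pi .
\]
As $t_2$ is arbitrary, the claim follows.
\end{proof}

We now follow the orbits beyond $t_1$. Let $(0,T)$ be the interval of existence. By \eqref{riccati} and \eqref{entry},
\begin{align}\label{lifespan}
L<-20\Lambda\quad\text{and}\quad T-t\le\frac{\Lambda}{|L(t)|}<\frac1{20}\qquad\text{for }t_1\le t<T .
\end{align}
We say that an orbit \emph{exits} if $L_1^2+L_2^2=1$ at some time in $(t_1,T)$. The value of $(L_1,L_2)$ at the first such time is its \emph{exit point}. From $t_1$ up to that time, or up to $T$ if the orbit does not exit, we have $|\log f_1|,|\log f_2|<1/10$. Since $(d-1)e^{1/5}<d+1\le\Lambda$ and $mL_3\le L+d$, it follows that on this interval
\begin{align}\label{block}
0<r_1,r_2<\Lambda,\qquad L_3<-19 .
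\end{align}

\begin{Lem}\label{lem:exit}
\begin{enumerate}
\item The set of parameters whose orbits exit is relatively open in \eqref{range}, and the exit point depends continuously on the parameters.
\item Suppose that an orbit does not exit. Then $V\to0$ as $t\to T$, and $|f_3''|\le Cf_3$ on $[t_1,T)$. The limit $u_0=-f_3'(T)$ is positive and satisfies $(m-1)u_0^2=\kappa$. Near $T$ the orbit is a solution as in Lemma \ref{lem:local} in the variable $T-t$, with $\s^m$ as the collapsing factor.
\end{enumerate}
\end{Lem}

\begin{proof}
At the exit time, \eqref{tangential}, \eqref{lifespan} and \eqref{block} give
\[
\tfrac12(L_1^2+L_2^2)'\ge20\Lambda-2\Lambda>0 .
\]
So the exit is transversal, which proves (1).

For (2) put $s=T-t$. We have $L\to-\infty$ as $s\to0$, since otherwise all $L_i$ would stay bounded and the orbit could be continued. Equation \eqref{radial} gives $L'\ge-CL^2$, hence $L\le-c/s$. Thus $V\to0$ and $f_3\to0$.

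Let $i\in\{1,2\}$. Then $VL_i\to0$. We integrate \eqref{flux} from $t$ to $T$ and use that $V$ decreases, which gives $|L_i|\le\Lambda s$. In particular $f_i=a_i+O(s^2)$ with $a_i>0$, and $f_i'=O(s)$. By \eqref{lifespan} we get $|LL_i|\le\Lambda^2$, so \eqref{tangential} shows that $|f_i''/f_i|\le C$.

Equation \eqref{radial} says that $\sum d_if_i''/f_i=-\Lambda$. Hence $|f_3''|\le Cf_3$, and $f_3'$ has a limit $-u_0\le0$ at $T$. If $u_0=0$, Gronwall's inequality would give $f_3\equiv0$. So $u_0>0$ and $f_3'=-u_0+O(s^2)$. Finally, the third equation in \eqref{tangential} reads
\[
f_3f_3''+(m-1)f_3'^2+f_3f_3'(pL_1+qL_2)=\kappa-\Lambda f_3^2 ,
\]
and letting $s\to0$ gives $(m-1)u_0^2=\kappa$. These are the hypotheses of Lemma \ref{lem:local}.
\end{proof}

It remains to find orbits which do not exit. The following two lemmas determine the side on which certain orbits leave.

\begin{Lem}\label{lem:side1}
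Let $\epsilon>0$ and $\Omega(\epsilon,\kappa)=\nu\in\Z$. Then the orbit exits, and $(-1)^\nu(L_1-L_2)>0$ at the exit point.
\end{Lem}

\begin{proof}
The function $v=(-1)^\nu w$ solves the linear equation $v''+Lv'+Uv=0$, with $v(t_1)=0$ and $v'(t_1)>0$. Up to the exit time we have $U<2\Lambda$. As long as $0\le v\le v'$ and $v'>0$, we therefore get
\[
(v'-v)'\ge(20\Lambda-1-2\Lambda)v'>0,\qquad (Vv')'=-VUv\ge-2\Lambda Vv' .
\]
So these inequalities for $v$ persist, and $Vv'$ is bounded below by a positive number. If the orbit did not exit, Lemma \ref{lem:exit} would give $Vv'\to0$. Hence it exits, with $v'=(-1)^\nu(L_1-L_2)>0$.
\end{proof}

\begin{Lem}\label{lem:side2}
Let $\kappa\ne m-1$. Then the $(0,\kappa)$-orbit exits, and at the exit point $L_1+L_2$ has the sign of $m-1-\kappa$.
\end{Lem}

\begin{proof}
Here $L_1=L_2=\ell$. Consider the functions
\[
A=-\frac{\varphi''}{\varphi}-1,\qquad B=\frac{1-\varphi'^2}{\varphi^2}-1,\qquad D=-\ell L_3-1,\qquad E=-\frac{f_3''}{f_3}-1,
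\]
which vanish on \eqref{singular}. Equations \eqref{tangential} and \eqref{radial} give
\begin{align}\label{weyl}
A+(d-1)B+mD=0,\qquad dA+mE=0 .
\end{align}
Differentiating the definitions, we find $B'=2\ell(A-B)$ and $D'=L_3(A-D)+\ell(E-D)$. Together with \eqref{weyl} this yields
\begin{align}\label{cooperative}
\begin{split}
A'&=(d-1)(\ell-L_3)B-\big((d-1)\ell+(m+1)L_3\big)A,\\
B'&=2\ell A-2\ell B .
\end{split}
\end{align}
At $t=0$ we have $A=B$, because $\varphi$ is odd with $\varphi'(0)=1$. We also have $L_3'(0)=(\kappa-\Lambda)/(d+1)$. Therefore
\[
D(0)=\frac{m-1-\kappa}{d+1},\qquad A(0)=B(0)=-\frac md\,D(0)\ne0 .
\]
Recall that $L_3<0$ up to the exit time. As long as $\ell>0$, the off-diagonal coefficients in \eqref{cooperative} are positive. Hence:
\begin{itemize}
\item[$(*)$] as long as $\ell>0$, both $A$ and $B$ have the sign of $\kappa-m+1$, and $D$ has the opposite sign.
\end{itemize}
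Recall also that $\ell>0$ on $(0,t_1]$. After $t_1$ and up to the exit time, $V\ell$ is strictly decreasing by \eqref{flux} and \eqref{block}.

Suppose that the orbit does not exit. Then $V\ell\to0$, so $\ell>0$ on $(0,T)$. By Lemma \ref{lem:exit}, $\varphi$ is even and $f_3$ is odd as a function of $T-t$, and therefore $D(T)=A(T)$. Now \eqref{weyl} gives $(m+1)A(T)+(d-1)B(T)=0$, and $(*)$ forces $B(T)=0$. On the other hand, $(\varphi^2B)'=2\varphi\varphi'A$ and $(*)$ show that $|\varphi^2B|$ is increasing. This is a contradiction, so the orbit exits, with $\ell=\pm1/\sqrt2$.

If $\kappa<m-1$, then $\ell$ cannot have a first zero before the exit time. Indeed, $D=-1$ at such a zero, whereas $D>0$ before it by $(*)$. So $\ell>0$ at the exit time.

Let $\kappa>m-1$ and suppose that $\ell>0$ at the exit time. Then $\ell>0$ at all earlier times, so $D<0$ at the exit time by $(*)$. But \eqref{block} gives $D>19/\sqrt2-1>0$ there. Hence $\ell<0$ at the exit time.
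\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $0<\delta\le\delta_0$ and $\kappa_\pm=m-1\pm\delta$. By Lemmas \ref{lem:exit} and \ref{lem:side2} there is $0<\epsilon_+\le\min(\delta,\epsilon_0)$ such that for $0<\epsilon\le\epsilon_+$ the $(\epsilon,\kappa_\pm)$-orbits exit with $\mp(L_1+L_2)>0$. Choose an integer $\nu$ with $\Omega(\epsilon_+,\kappa)<\nu$ for all $\kappa\in[\kappa_-,\kappa_+]$. By Proposition \ref{prop:omega} there is $\epsilon_-\in(0,\epsilon_+)$ with $\Omega(\epsilon_-,\kappa)>\nu+1$ for all such $\kappa$. Put
\[
\mathcal R=[\epsilon_-,\epsilon_+]\times[\kappa_-,\kappa_+],\qquad
S=\{(\epsilon,\kappa)\in\mathcal R\mid \nu\le\Omega(\epsilon,\kappa)\le\nu+1\}.
\]
We claim that some orbit with parameters in $S$ does not exit.

Assume the contrary. Evaluate
\[
F_1=(-1)^\nu(L_1-L_2),\qquad F_2=L_1+L_2
\]
at the exit point. These are continuous functions on the compact set $S$, and they have no common zero. By Lemma \ref{lem:side1}, $F_1>0$ where $\Omega=\nu$ and $F_1<0$ where $\Omega=\nu+1$. Tietze's theorem, applied separately on $\{\Omega\le\nu\}$ and on $\{\Omega\ge\nu+1\}$, extends $F_1$ to a continuous function on $\mathcal R$ which is positive on the first set and negative on the second. The function $F_2$ is defined and continuous on the union of $S$ with the two sides $\kappa=\kappa_\pm$, and we extend it continuously to $\mathcal R$.

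Now $F_1$ has opposite signs on the sides $\epsilon=\epsilon_\pm$, and $F_2$ has opposite signs on the sides $\kappa=\kappa_\pm$. By the Poincar\'e--Miranda theorem they have a common zero in $\mathcal R$. Since $F_1\neq0$ outside $S$, this zero lies in $S$. This contradiction proves the claim.

\smallskip

Letting $\delta\to0$, we obtain parameters $(\epsilon_j,\kappa_j)\to(0,m-1)$ with $\epsilon_j>0$ whose orbits do not exit. Let $T_j$ be their final times and let $u_j=-f_3'(T_j)$. Take for $g_3$ the round metric of radius $1/u_j$ on $\s^m$. By Lemma \ref{lem:exit} it satisfies $\Ric=\kappa_jg_3$. By Lemmas \ref{lem:local} and \ref{lem:exit}, the metric \eqref{ansatz} extends to a smooth Einstein metric $g^{(j)}$ on
\[
\big((D^{p+1}\times\s^m)\cup_{\mathrm{id}}(\s^p\times D^{m+1})\big)\times Q=\s^{p+m+1}\times Q .
\]
The choice $p=2$, $m=k-3$ covers all $k\ge4$ and $2\le q\le6$.

For fixed $t\in[t_1,\pi/2)$ and large $j$, Lemma \ref{lem:exit} and \eqref{lifespan} give $|u_j+f_3'(t)|\le C/|L(t)|$. Letting first $j\to\infty$ and then $t\to\pi/2$, we see that $u_j\to1$. Together with Proposition \ref{prop:convergence} this shows that
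\begin{align}\label{limit}
g^{(j)}\to g_\infty\quad\text{smoothly on compact subsets of }(0,\tfrac\pi2)\times\s^p\times Q\times\s^m .
\end{align}
In particular the volumes are bounded away from zero.

At $t=0$ the sectional curvatures of planes tangent to $Q$ are those of $\epsilon_j^2g_2$. So the maximum of the sectional curvature tends to infinity. Since all $g^{(j)}$ have the same Einstein constant, a subsequence is pairwise non-homothetic.

Finally, if $X$ is tangent to the $i$-th factor, then $\partial_t\wedge X$ is an eigenvector of the curvature operator with eigenvalue $-f_i''/f_i$. At $t=\pi/4$ these three eigenvalues tend to $1$ by \eqref{limit}. For large $j$ the holonomy algebra at such a point therefore contains all $\partial_t\wedge X$, and these generate $\mathfrak{so}(n)$. Discarding finitely many $j$ completes the proof.
\end{proof}

\section{Second variation and proof of Theorem \ref{thm:stability}}\label{sec:stability}

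We use two standard facts about an Einstein metric, see \cite[Chapters 1, 4 and 12]{Be}. First, the derivative of $\Ric-\Lambda g$ in the direction of a TT-tensor $h$ is $\frac12(\Delta_L-2\Lambda)h$. This is the operator which governs the second variation of the total scalar curvature. Second, the trace and the divergence intertwine $\Delta_L$ with the Hodge Laplacians on functions and on $1$-forms. On a closed Einstein manifold, an eigentensor of $\Delta_L$ with negative eigenvalue is therefore a TT-tensor.

\begin{Lem}\label{lem:jacobi}
For $\psi\in C_c^\infty(0,\pi/2)$ let $h_\psi=\psi(t)\sin^2t\,(qg_1-pg_2)$. With respect to $g_\infty$ we have $|h_\psi|^2=pqd\,\psi^2$ and $(\Delta_L-2\Lambda)h_\psi=h_{\mathcal J\psi}$, where
\[
\mathcal J\psi=-\psi''-(d\cot t-m\tan t)\psi'-\frac{2(d-1)}{\sin^2t}\psi .
\]
\end{Lem}

\begin{proof}
The formula for the norm is immediate. The tensor $h_\psi$ is trace-free. Its divergence is a multiple of $pq\,\psi\,(L_1-L_2)\,dt$, which vanishes on \eqref{singular}. Moreover, $h_\psi$ is the derivative at $s=0$ of the metrics \eqref{ansatz} with
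\[
f_1=e^{sq\psi/2}\sin t,\qquad f_2=e^{-sp\psi/2}\sin t,\qquad f_3=\cos t .
\]
Along this family $L$ does not change. The eigenvalues of $\Ric-\Lambda g$ are $-L_i'-LL_i+r_i-\Lambda$ on the three factors and $-L'-\sum d_iL_i^2-\Lambda$ on $\partial_t$. Their derivatives at $s=0$ are $\frac q2\mathcal J\psi$, $-\frac p2\mathcal J\psi$, $0$ and $0$, whence the claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:stability}]
By Lemma \ref{lem:jacobi}, the Rayleigh quotient of $\Delta_L$ at $h_\psi$ with respect to $g_\infty$ is
\begin{align}\label{rayleigh}
2\Lambda+\frac{\int\big(\psi'^2-2(d-1)\psi^2/\sin^2t\big)\sin^dt\cos^mt\,dt}{\int\psi^2\sin^dt\cos^mt\,dt}.
\end{align}
For $\chi\in C_c^\infty(\R)$ and $\psi_0(t)=t^{-(d-1)/2}\chi(\log t)$ we compute
\[
\int_0^\infty\Big(\psi_0'^2-\frac{2(d-1)}{t^2}\psi_0^2\Big)t^d\,dt
=\int_\R\Big(\chi'^2-\frac{(d-1)(9-d)}4\chi^2\Big)d\sigma .
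\]
Since $d\le8$, we can fix $\chi$ so that this is negative. For $\psi(t)=\psi_0(t/\lambda)$ the quotient \eqref{rayleigh} then tends to $-\infty$ as $\lambda\to0$. Hence there are $N$ functions $\psi_1,\dots,\psi_N$ with disjoint compact supports in $(0,\pi/2)$ for which \eqref{rayleigh} is smaller than $-N$.

By \eqref{limit}, for large $j$ the Rayleigh quotients of $h_{\psi_1},\dots,h_{\psi_N}$ with respect to $g^{(j)}$ are also smaller than $-N$. As the supports are disjoint, the same holds on their span. By the min-max principle, the Lichnerowicz Laplacian of $g^{(j)}$ has at least $N$ eigenvalues below $-N$. These eigenvalues are negative, so the corresponding eigentensors are TT-tensors.
\end{proof}

\end{document}
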